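\documentclass{amsart}
\usepackage{amssymb, amsthm, amsmath, amsfonts}
\input xy
\xyoption{all}

\newtheorem{lemma}{LEMMA}[section]
\newtheorem{thm}[lemma]{THEOREM}
\newtheorem{prop}[lemma]{PROPOSITION}
\newtheorem{cor}[lemma]{COROLLARY}
\newtheorem{defn}[lemma]{DEFINITION}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\z}{{\bf z}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title{Injectivity of the solenoid map for H\'enon maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a dissipative H\'enon map with connected Julia set, the fibers of the Bedford--Smillie solenoid map are connected. Consequently the solenoid map is a conjugacy for every hyperbolic, unstably connected H\'enon map. With no hyperbolicity assumption, it is a conjugacy whenever the degree $d$ and the Jacobian $b$ satisfy $|b|\le d^{-1/4}$, and almost every fiber is a point whenever $|b|<1$.
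\end{abstract}
\maketitle

\section{Introduction}

This paper is about the two-dimensional analogue of the B\"ottcher coordinate. We prove that it is injective for all hyperbolic, unstably connected H\'enon maps. We also prove injectivity without hyperbolicity, provided that the Jacobian is not too close to $1$ in modulus.

Write $\mathbb D$ for the closed unit disk. If a polynomial $P$ of degree $d\ge2$ has connected filled Julia set $K$, its B\"ottcher coordinate is a conformal isomorphism $\C\setminus K\to\C\setminus\mathbb D$ conjugating $P$ to $z\mapsto z^d$. Thus an external ray is determined by its angle, whether or not $P$ is hyperbolic.

Now let $H$ be a H\'enon map of $\C^2$, of degree $d$ and Jacobian $b$. Let $K^+$ and $K^-$ be the sets of points with bounded forward and backward orbits, and let $J^\pm=\partial K^\pm$ and $J=J^+\cap J^-$. The role of $\C\setminus K$ is played by $J^-_+=J^-\setminus K^+$. Hubbard and Oberste-Vorth \cite{HO} constructed a B\"ottcher function $\varphi^+$ near infinity. Bedford and Smillie \cite{BS6} extended it to $J^-_+$ when $H$ is \emph{unstably connected}, a condition which for $|b|\le1$ is equivalent to the connectivity of $J$. The model space is the exterior solenoid
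\[\Sigma_+=\{\z=(z_j)_{j\in\mathbb Z}: |z_j|>1,\ z_{j+1}=z_j^d\},\]
with the shift $\sigma$. The \emph{solenoid map} $\Phi(p)_j=\varphi^+(H^j(p))$ gives a commutative diagram
\[\xymatrix{J^-_+ \ar[r]^{H} \ar[d]_{\Phi} & J^-_+ \ar[d]^{\Phi}\\ \Sigma_+ \ar[r]^{\sigma} & \Sigma_+}\]
and the question is whether $\Phi$ is injective.

For hyperbolic $H$, Bedford and Smillie \cite{BS7} showed that $\Phi$ is a finite covering. They did not determine its degree, but obtained a conjugacy by modifying $\Phi$. Mummert \cite{Mu} proved that the Buzzard--Verma holomorphic motion \cite{BV} respects $\Phi$, so that the degree is constant in hyperbolic families. He also proved that the degree is one for the maps $(y,P(y)-bx)$, where $P$ is hyperbolic with connected Julia set and $b$ lies in a hyperbolic, unstably connected component adjacent to $b=0$ \cite[Theorem 1.4]{Mu}. He left open the case of maps that do not come from one dimension. Later Dujardin and Lyubich \cite{DL1} showed that $J^-_+$ moves holomorphically, preserving $\varphi^+$, in any holomorphic family of unstably connected maps. We know of no further results on the injectivity of $\Phi$.

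Our results are not perturbative, and they apply to arbitrary compositions of H\'enon maps.

\begin{thm}\label{connected}
If $H$ is unstably connected and $|b|<1$, then every fiber of $\Phi$ is connected.
\end{thm}

\begin{thm}\label{main}
Let $H$ be unstably connected, and suppose that at least one of the following holds:
\begin{enumerate}
\item[(a)] $H$ is hyperbolic;
\item[(b)] $|b|\le d^{-1/4}$.
\end{enumerate}
Then $\Phi:J^-_+\to\Sigma_+$ is a homeomorphism, and hence conjugates $H$ to $\sigma$.
\end{thm}

Case (a) contains Mummert's theorem and settles the question he left open. Case (b) needs no information about the dynamics on $J$. For quadratic maps it covers the whole connectedness locus in the range $0<|b|\le 2^{-1/4}=0.84\ldots$, including the semi-parabolic maps with connected Julia set found by Radu and Tanase \cite{RT}.

\begin{cor}\label{cor}
Under the hypotheses of Theorem \ref{main}, each solenoidal angle belongs to exactly one external ray. If $H_1$ and $H_2$ have the same degree and both satisfy these hypotheses, then $\Phi_2^{-1}\Phi_1$ is a conjugacy between their sets $J^-_+$ which is holomorphic on leaves.
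\end{cor}

For non-hyperbolic maps with $d^{-1/4}<|b|<1$ we do not prove injectivity, but we can bound the set where it might fail. For $|\zeta|>1$ let $T_\zeta=\{\z\in\Sigma_+:z_0=\zeta\}$. Prescribing $z_{-k}$ divides this Cantor set into $d^k$ \emph{cylinders of depth $k$}. Give $T_\zeta$ the ultrametric and the probability measure for which each of these has diameter and mass $d^{-k}$. Then $T_\zeta$ has dimension $1$.

\begin{thm}\label{dim}
Let $H$ be unstably connected with $d^{-1/4}<|b|<1$. For every $\zeta$, the set of $\z\in T_\zeta$ whose fiber $\Phi^{-1}(\z)$ is not a single point has measure zero, and its Hausdorff dimension is at most $1+4\log|b|/\log d<1$.
\end{thm}

As in \cite[Lemma 2.4]{BS6}, we regard the leaves of $J^-_+$ as a holomorphic motion parametrized by $\log\varphi^+$. We extend this motion by S\l odkowski's theorem, and apply Harnack's inequality to the Green function $G^-$ along the new orbits. This is a familiar device for motions over a parameter space (compare \cite{DL1}). The main new point is that a disconnected fiber would produce the case of equality in Harnack's inequality, and equality would force $H^{-1}$ to be unstably connected. That is impossible when $|b|<1$. The fibers are then shown to be points by the classical length--area method, applied to level curves of a Green function in the spirit of Branner and Hubbard \cite{BH}. For hyperbolic maps, a bound on the Jacobian is used for a related purpose in \cite{DL2}.

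Section 3 constructs the motion and section 4 excludes the case of equality. Theorems \ref{connected} and \ref{main}(a) are proved in section 5, and the remaining statements in section 6.

\section{Preliminaries}

By \cite{FM}, after a conjugation we may write $H=F_1\circ\cdots\circ F_m$ with
\[F_j(x,y)=(y,P_j(y)-b_jx),\]
where $P_j$ is monic of degree at least $2$ and $b_j\ne0$. Then $d=\prod\deg P_j$ and $b=\prod b_j$. Put $U^\pm=\C^2\setminus K^\pm$. The following facts are standard; see \cite{BS1}, \cite{HO} and \cite[\S1]{BS6}.

\begin{enumerate}
\item The Green functions $G^\pm=\lim d^{-n}\log^+\|H^{\pm n}\|$ are continuous and plurisubharmonic. They vanish exactly on $K^\pm$, are pluriharmonic on $U^\pm$, and satisfy $G^\pm\circ H=d^{\pm1}G^\pm$.
\item The function $\max(G^+,G^-)$ is proper. Hence a family of holomorphic maps into $\C^2$ on which $G^+$ and $G^-$ are locally uniformly bounded is normal.
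\item As $(x,y)\to\infty$, we have $x/y\to0$ in $\{G^-\le1\}$ and $y/x\to0$ in $\{G^+\le1\}$.
\item For large $R$, let $V^+=\{|y|>\max(|x|,R)\}$ and $V^-=\{|x|>\max(|y|,R)\}$. There are holomorphic functions $\varphi^\pm$ on $V^\pm$ with $\log|\varphi^\pm|=G^\pm$. Moreover $H(V^+)\subset V^+$, $\varphi^+\circ H=(\varphi^+)^d$, $\varphi^+=y+O(1)$, and $(x,\varphi^+)$ is a global coordinate system on $V^+$.
\end{enumerate}

If $|b|<1$, then $K^-=J^-$. Indeed, $H^{-1}$ expands volume and maps each compact set $K^-\cap\{G^+\le A\}$ into itself, so $K^-$ has volume zero.

Fix a large $t_0>0$ and set
\[\Pi=\{\re w>0\},\qquad \Pi_0=\{\re w>t_0\}.\]
By (4) and Rouch\'e's theorem, for $w\in\Pi_0$ and $|x|<\frac34|e^w|$ there is a unique point $\iota(x,w)\in V^+$ with first coordinate $x$ at which $\varphi^+=e^w$. The map $\iota$ is locally biholomorphic. By (3) we may take $t_0$ so large that
\begin{equation}\label{trap}
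G^-(p)\le1,\ \ G^+(p)>t_0\quad\Longrightarrow\quad p=(x,y)\in V^+,\ \ |x|\le\tfrac14|\varphi^+(p)|.
\end{equation}

We will use Harnack's inequality in its sharp form. If $u$ is a positive harmonic function on $\Pi_0$, then as $w$ moves to the right along a horizontal line,
\begin{equation}\label{harnack}
(\re w-t_0)\,u(w)\ \text{ is nondecreasing},\qquad \frac{u(w)}{\re w-t_0}\ \text{ is nonincreasing}.
\end{equation}

The map $H$ is \emph{unstably connected} if, for some saddle periodic point $q$, some component of $W^u(q)\cap U^+$ is simply connected. A \emph{complex disk} is the image of an injective holomorphic immersion of the open unit disk, or equivalently of $\Pi$. A positive harmonic function is \emph{minimal} if it spans an extreme ray in the cone of all positive harmonic functions. The function $\re w$ on $\Pi$ is an example.

\begin{defn}[\cite{BS6}, \S2]
A complex disk $\mathcal O$ satisfies {\bf condition $(\dagger)$} if $\mathcal O\subset J^-_+$, the restriction $G^+|_{\mathcal O}$ is minimal, and for each $j\in\mathbb Z$ the disks $\mathcal O$ and $H^j(\mathcal O)$ are either disjoint or equal.
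\end{defn}

\begin{thm}[Bedford--Smillie, \cite{BS6} \S4, Theorem 2.1, Corollary 7.4]\label{bs6}\
\begin{enumerate}
\item If $H$ is unstably connected, then some complex disk satisfies $(\dagger)$.
\item If some complex disk satisfies $(\dagger)$, then $\varphi^+$ extends to a continuous map $J^-_+\to\C\setminus\mathbb D$ with $\varphi^+\circ H=(\varphi^+)^d$. Furthermore, $J^-_+$ is laminated by complex disks, and on each leaf $\varphi^+$ is a holomorphic covering of $\C\setminus\mathbb D$.
\item If $|b|<1$, then $H^{-1}$ is not unstably connected.
\end{enumerate}
\end{thm}

The converse of (1) is implicit in \cite[Theorem 0.1]{BS6}. Since we rely on it, we include the argument.

\begin{lemma}\label{converse}
If some complex disk satisfies $(\dagger)$, then $H$ is unstably connected.
\end{lemma}

\begin{proof}
Let $q$ be a saddle point of period $s$. The set $W^u(q)\cap U^+$ is nonempty and lies in $J^-_+$ \cite{BS2}. Let $L$ be the leaf through one of its points $p$. The maps $H^{-ns}|_L$, $n\ge0$, form a normal family, and $H^{-ns}(p)\to q$. By equicontinuity there is a neighborhood $N$ of $p$ in $L$ such that $H^{-ns}(N)$ stays in a small neighborhood of $q$ for all large $n$. It therefore lies in the local unstable manifold of $q$. Thus $H^{-ns}\to q$ on $N$, and by normality the convergence holds locally uniformly on $L$. Hence $L$ is an open subset of the Riemann surface $W^u(q)$. So $W^u(q)\cap U^+$ is a disjoint union of leaves, each open and simply connected, and these are its components.
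\end{proof}

Suppose now that $H$ is unstably connected. Given $p\in J^-_+$ and $w_0$ with $e^{w_0}=\varphi^+(p)$, there is a unique parametrization $\ell:\Pi\to J^-_+$ of the leaf through $p$ with $\ell(w_0)=p$ and $\varphi^+(\ell(w))=e^w$. It satisfies
\begin{equation}\label{leaf}
\Phi(\ell(w))_j=\Phi(p)_j\,e^{d^j(w-w_0)}\qquad(j\in\mathbb Z).
\end{equation}
For $j\ge0$ this is the functional equation. For $j<0$, both sides are continuous $d^{-j}$-th roots of $e^w$, and they agree at $w_0$.

By \eqref{leaf} the image of a leaf is dense in $\Sigma_+$. The map $\Phi$ is continuous, and it is proper by fact (2). Hence it is surjective, and it is a homeomorphism as soon as it is injective.

\begin{thm}[Bedford--Smillie, \cite{BS7} Theorem 4.3, Corollary A.3]\label{bs7}
If $H$ is hyperbolic and unstably connected, then $\Phi$ is a covering map of finite degree, and $|b|\neq1$.
\end{thm}

\section{Holomorphic motions}

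\begin{defn}
A {\bf holomorphic motion} of $X\subset\hat\C$ over $\Pi_0$, centered at $w_0$, is a family of injections $h_w:X\to\hat\C$, $w\in\Pi_0$, such that $h_{w_0}$ is the identity and $w\mapsto h_w(x)$ is holomorphic for each $x\in X$.
\end{defn}

Since $\Pi_0$ is conformally a disk, the following theorem applies.

\begin{thm}[S\l odkowski \cite{Sl}, Ma\~n\'e--Sad--Sullivan \cite{MSS}]\label{slod}
Every holomorphic motion of $X$ over $\Pi_0$ extends to a holomorphic motion of $\hat\C$ over $\Pi_0$. The extension is continuous in $(w,x)$, and each $h_w$ is an orientation-preserving homeomorphism of $\hat\C$.
\end{thm}

For the rest of this section $H$ is unstably connected and $|b|<1$, so that $J^-_+=K^-\cap U^+$. For $w\in\Pi_0$ put
\[D_w=\{|x|\le\tfrac12|e^w|\},\qquad S_w=\{\iota(x,w):x\in D_w\},\qquad g_w(x)=G^-(\iota(x,w)),\]
and let $E_w=\{x\in D_w:g_w(x)=0\}$. By \eqref{trap}, the closed disk $S_w$ contains every point of $J^-_+$ at which $\varphi^+=e^w$, and $G^->1$ on its boundary circle $\partial S_w$.

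Fix $w_0\in\Pi_0$, and write $t_1=\re w_0$, $\zeta=e^{w_0}$, $D=D_{w_0}$ and $E=E_{w_0}$. For $x\in E$, let $\ell_x$ be the leaf parametrization with $\ell_x(w_0)=\iota(x,w_0)$, and define $h_w(x)$ by
\[\ell_x(w)=\iota(h_w(x),w),\qquad w\in\Pi_0.\]
By the uniqueness of leaf parametrizations, $h_w$ is a bijection from $E$ to $E_w$. For $|x|\ge\frac12|\zeta|$, including $x=\infty$, put $h_w(x)=xe^{w-w_0}$. By \eqref{trap}, the two definitions together form a holomorphic motion. Extend it to $\hat\C$ by Theorem \ref{slod}. Then $h_w(D)=D_w$, and we may define
\[\Lambda_w(x)=\iota(h_w(x),w),\qquad u_x(w)=G^-(\Lambda_w(x))\qquad(x\in D,\ w\in\Pi_0).\]

Each $\Lambda_w:D\to S_w$ is a homeomorphism. The point $\Lambda_w(x)$ is continuous in $(w,x)$ and holomorphic in $w$, and $G^+(\Lambda_w(x))=\re w$. If $x\in E$, then $u_x\equiv0$. If $x\notin E$, then $\Lambda_w(x)\in U^-$ for all $w$, so $u_x$ is a positive harmonic function. We do not claim that the extended motion respects the dynamics.

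Define $\hat\Phi:E\to T_\zeta$ by $\hat\Phi(x)=\Phi(\iota(x,w_0))$. The fibers of $\Phi$ over $T_\zeta$ are the images under $\iota(\cdot,w_0)$ of the fibers of $\hat\Phi$. The next lemma encloses the preimage of each cylinder in a Jordan domain. Put
\[w_k=w_0+(d^k-1)t_1,\qquad\text{so that}\quad \re w_k=d^kt_1.\]

\begin{lemma}\label{disks}
There are constants $C,M>0$ such that, for all large $k$, there are pairwise disjoint closed Jordan domains $Q_k(\xi)\subset\operatorname{int}D$, indexed by the $d^k$-th roots $\xi$ of $\zeta$, with the following properties.
\begin{enumerate}
\item $Q_k(\xi)\cap E=\{x\in E:\hat\Phi(x)_{-k}=\xi\}$.
\item $u_x(w_k)\le Cd^{-k}$ for $x\in Q_k(\xi)$, and $u_x(w_k)\ge d^{-k}$ for $x\in\partial Q_k(\xi)$.
\item For every $w\in\Pi_0$, the measure $\Delta g_w$ gives mass $Md^{-k}$ to $h_w(Q_k(\xi))$.
\end{enumerate}
\end{lemma}

\begin{proof}
The union of the disks $S_v$ with $\re v=t_1$ is compact. Let $C$ be the maximum of $G^-$ on it, and take $k$ so large that $Cd^{-k}\le1$. Given $\xi$, choose $v$ with
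\[e^v=\xi\,e^{(w_k-w_0)/d^k}.\]
Then $\re v=t_1$ and $e^{d^kv}=e^{w_k}$. On $H^k(S_v)$ we have $\varphi^+=e^{w_k}$ and $G^-\le Cd^{-k}\le1$. By \eqref{trap}, $H^k(S_v)$ lies in $S_{w_k}\setminus\partial S_{w_k}$. Define
\[Q_k(\xi)=\Lambda_{w_k}^{-1}\big(H^k(S_v)\big).\]
Distinct roots $\xi$ give disjoint disks $S_v$, so these Jordan domains are disjoint. Property (2) holds because $G^-\le C$ on $S_v$ and $G^->1$ on $\partial S_v$.

For (1), let $x\in E$ and $p=H^{-k}(\Lambda_{w_k}(x))\in J^-_+$. By \eqref{leaf},
\[\varphi^+(p)=\hat\Phi(x)_{-k}\,e^{(w_k-w_0)/d^k}.\]
Now $p\in S_v$ if and only if $\varphi^+(p)=e^v$, that is, if and only if $\hat\Phi(x)_{-k}=\xi$.

For (3), normalize $d^c$ so that $dd^c$ is the Laplacian in one variable. The form $d^cG^-$ is closed on $U^-$. It therefore has a period along every continuous loop in $U^-$, and this period is a homotopy invariant. By Green's formula, the mass in (3) is the period along the positively oriented loop $\Lambda_w(\partial Q_k(\xi))$. By (2) these loops lie in $U^-$. They vary continuously with $w$, so we may take $w=w_k$. The loop is then $H^k(\partial S_v)$, whose period is $d^{-k}$ times that of $\partial S_v$. By homotopy again, the period $M$ of $\partial S_v$ does not depend on $v\in\Pi_0$. It is positive, because $g_v$ is subharmonic and not harmonic: it vanishes on $E_v$ and is positive on $\partial D_v$.
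\end{proof}

\section{Growth of $G^-$ along the motion}

By \eqref{harnack}, a positive harmonic function on $\Pi_0$ cannot decay faster than $1/\re w$ along a horizontal ray. We now show that the functions $u_x$ never attain this rate. The connectivity of $J$ plays no role here.

\begin{prop}\label{escape}
Suppose $|b|<1$. Let $\gamma:\Pi_0\to U^-$ be a holomorphic map with $G^+(\gamma(w))=\re w$. Then $\re w\cdot G^-(\gamma(w))\to\infty$ along every horizontal ray.
\end{prop}

\begin{proof}
After a vertical translation, the ray lies on the real axis. Put $u=G^-\circ\gamma$ and suppose that the conclusion fails. By \eqref{harnack}, $tu(t)$ then tends to a limit $a\in(0,\infty)$ as $t\to\infty$. We will construct a disk that satisfies $(\dagger)$ for $H^{-1}$.

\smallskip
\emph{Step 1: rescaling.} For $\re w>t_0/d^n$, let $\gamma_n(w)=H^{-n}(\gamma(d^nw))$. Then
\[G^+(\gamma_n(w))=\re w,\qquad G^-(\gamma_n(w))=d^nu(d^nw).\]
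The functions $d^nu(d^nw)$ are positive and harmonic, and they tend to $a/t$ at each real $t>0$. By Harnack's inequality they are locally uniformly bounded on $\Pi$. So a subsequence of $(\gamma_n)$ converges to a holomorphic map $\gamma_\infty:\Pi\to\C^2$.

Put $\beta(\omega)=\gamma_\infty(a/\omega)$ for $\omega\in\Pi$. Then $G^-\circ\beta$ is a positive harmonic function with $G^-(\beta(s))=s$ for $s>0$. In its Herglotz representation, the coefficient of $\re\omega$ is $\lim_{s\to\infty}G^-(\beta(s))/s=1$. The remaining term is a nonnegative harmonic function that vanishes on the real axis, so it is zero. Therefore
\begin{equation}\label{beta}
G^-(\beta(\omega))=\re\omega,\qquad G^+(\beta(\omega))=\frac{a\re\omega}{|\omega|^2}.
\end{equation}

\emph{Step 2: translation.} Let $\beta_n(\omega)=\beta(\omega+in)$. By \eqref{beta} these maps form a normal family. Pass to a subsequence converging to $\psi:\Pi\to\C^2$. Then
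\[G^-(\psi(\omega))=\re\omega,\qquad G^+(\psi(\omega))=0.\]
The first identity shows that $\psi$ is an immersion into $U^-$. Each $\psi(\omega)$ lies in $K^+$ and is a limit of points of $U^+$. Hence $\mathcal O=\psi(\Pi)$ is contained in $J^+\cap U^-$.

\smallskip
\emph{Step 3: intersections.} Suppose that $\psi(\omega_1)=H^j(\psi(\omega_2))$ for some $j\in\mathbb Z$. Comparing values of $G^-$ gives $\re\omega_2=d^j\re\omega_1$. So $A(\omega)=d^j(\omega-\omega_1)+\omega_2$ is an automorphism of $\Pi$. We claim that
\begin{equation}\label{same}
\psi=H^j\circ\psi\circ A.
\end{equation}
This is trivial if $j=0$ and $\omega_1=\omega_2$, so we exclude that case. Put $\tilde\psi=H^j\circ\psi\circ A$ and $\tilde\beta_n=H^j\circ\beta_n\circ A$. Along each of $\psi$, $\tilde\psi$, $\beta_n$ and $\tilde\beta_n$ we have $G^-=\re\omega$.

Let $N$ be a small disk about $\omega_1$. We first check that
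\begin{equation}\label{disjoint}
\beta_n(N)\cap\tilde\beta_n(N)=\emptyset\quad\text{for large }n.
\end{equation}
Suppose $\beta_n(\omega)=\tilde\beta_n(\omega')$ with $\omega,\omega'\in N$. Comparing $G^-$ and $G^+/G^-$ at this point, we find from \eqref{beta} that
\[\re\omega=\re\omega',\qquad |A(\omega')+in|=d^j|\omega+in|.\]
If $j\ne0$, the second equation fails for large $n$, since the ratio of the two moduli tends to $1$ uniformly. If $j=0$ and $n$ is large, then $A(\omega')+in$ and $\omega+in$ have the same real part, the same modulus, and positive imaginary parts. Hence $\omega=A(\omega')=\omega'+\omega_2-\omega_1$. This is impossible once the diameter of $N$ is less than $|\omega_2-\omega_1|$, and \eqref{disjoint} follows.

Near $p=\psi(\omega_1)$, write $G^-=\re\lambda$ with $\lambda$ holomorphic and $\lambda(p)=\omega_1$. Near $\omega_1$ we then have $\lambda\circ\psi(\omega)=\lambda\circ\tilde\psi(\omega)=\omega$. In particular $d\lambda\ne0$ at $p$, so there are local coordinates $(\lambda,\eta)$ at $p$. After shrinking $N$, we have on $N$, for large $n$,
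\[\lambda\circ\beta_n(\omega)=\omega+ic_n,\qquad \lambda\circ\tilde\beta_n(\omega)=\omega+i\tilde c_n,\]
with real constants $c_n,\tilde c_n\to0$. By \eqref{disjoint}, the functions
\[\eta\big(\beta_n(\omega-ic_n)\big)-\eta\big(\tilde\beta_n(\omega-i\tilde c_n)\big)\]
have no zeros on a fixed smaller disk about $\omega_1$. Their limit $\eta\circ\psi-\eta\circ\tilde\psi$ vanishes at $\omega_1$, so by Hurwitz's theorem it vanishes identically. Thus $\psi=\tilde\psi$ near $\omega_1$, and \eqref{same} follows by analytic continuation.

\smallskip
\emph{Step 4: conclusion.} By \eqref{same}, the sets $\mathcal O$ and $H^j(\mathcal O)$ are equal whenever they meet.

Next we show that $\psi$ is injective. If $\psi(\omega_1)=\psi(\omega_2)$, then by \eqref{same} the number $i\tau=\omega_2-\omega_1$ is a purely imaginary period of $\psi$. Fix $n\ge0$. The point $H^n(\psi(\omega))$ lies in $K^+$, and $G^-$ equals $d^{-n}\re\omega$ there. So it lies in $V^-$ when $\re\omega$ is large. On such a half-plane, $\varphi^-\circ H^n\circ\psi$ is a holomorphic function of modulus $|e^{\omega/d^n}|$, hence a nonzero constant multiple of $e^{\omega/d^n}$. It has period $i\tau$, so $\tau\in2\pi d^n\mathbb Z$. Since $n$ is arbitrary, $\tau=0$.

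Thus $\mathcal O$ is a complex disk in $J^+\cap U^-$ on which $G^-$ is the minimal function $\re\omega$, and it is disjoint from or equal to each of its iterates. This is condition $(\dagger)$ for $H^{-1}$, which is itself conjugate to a composition of H\'enon maps. By Lemma \ref{converse}, $H^{-1}$ is unstably connected. This contradicts Theorem \ref{bs6}(3).
\end{proof}

\section{The fibers of the solenoid map}

\begin{proof}[Proof of Theorem \ref{connected}]
Let $\z\in\Sigma_+$. Since $H^n$ maps $\Phi^{-1}(\z)$ homeomorphically onto $\Phi^{-1}(\sigma^n\z)$, we may assume that $z_0=e^{w_0}$ with $w_0\in\Pi_0$. We use the motion of section 3 centered at $w_0$, and show that the nonempty set $Y=\hat\Phi^{-1}(\z)$ is connected.

By Lemma \ref{disks}(1), each of the continua $Q_k=Q_k(z_{-k})$ contains $Y$. Along a subsequence they converge in the Hausdorff metric to a continuum $Q$ with $Y\subset Q\subset D$.

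Let $x\in Q$, and write $x=\lim x_k$ with $x_k\in Q_k$. Fix $s\ge0$. For large $k$, the point $w_k$ lies to the right of $w_0+s$ on the same horizontal line. By \eqref{harnack} and Lemma \ref{disks}(2),
\[(t_1+s-t_0)\,u_{x_k}(w_0+s)\le(d^kt_1-t_0)\,u_{x_k}(w_k)\le Ct_1.\]
(This holds trivially if $x_k\in E$.) Letting $k\to\infty$ gives
\[(t_1+s-t_0)\,u_x(w_0+s)\le Ct_1\qquad\text{for all }s\ge0.\]
If $x\notin E$, this contradicts Proposition \ref{escape} applied to $\gamma(w)=\Lambda_w(x)$.

Hence $Q\subset E$. The map $\hat\Phi$ is continuous on $E$, and $T_\zeta$ is totally disconnected, so $\hat\Phi$ is constant on $Q$. Since $Q$ contains $Y$, we conclude that $Y=Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(a)]
Theorem \ref{bs6}(3), applied to $H^{-1}$, shows that $|b|\le1$. By Theorem \ref{bs7}, $|b|<1$ and the fibers of $\Phi$ are finite. By Theorem \ref{connected} they are connected, so they are points. As noted in section 2, $\Phi$ is then a homeomorphism.
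\end{proof}

\section{Without hyperbolicity}

In general we must still rule out fibers that are nontrivial continua. Such a continuum is surrounded by a region of comparatively large area on which $G^-$ is small. On the other hand, dissipation makes the sublevel sets of $G^-$ thin. The first of these statements comes from the following length--area estimate.

\begin{lemma}\label{area}
Let $Q\subset\C$ be a closed Jordan domain. Let $g\ge0$ be continuous on $Q$, subharmonic in its interior, and harmonic where it is positive. Suppose that $g\ge r>0$ on $\partial Q$, and let $\mu$ be the total mass of $\Delta g$. If $\{g=0\}$ contains a connected set of diameter at least $\delta$, then
\[\mu\cdot\area\{x\in Q:g(x)<r\}\ge4\delta^2r.\]
\end{lemma}

\begin{proof}
For all but countably many $s\in(0,r)$, the level set $\Gamma_s=\{g=s\}$ is a finite union of smooth closed curves in the interior of $Q$, on which $\nabla g\neq0$, and it bounds $\{g<s\}$. One of these curves surrounds the given connected set, so $\Gamma_s$ has length at least $2\delta$. Since $\Delta g$ is carried by $\{g=0\}$, Green's formula gives $\int_{\Gamma_s}|\nabla g|\,|dx|=\mu$. By the Cauchy--Schwarz inequality,
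\[4\delta^2\le\mu\int_{\Gamma_s}\frac{|dx|}{|\nabla g|}.\]
Integrate over $s\in(0,r)$ and apply the coarea formula.
\end{proof}

We return to the setting of section 3. For $\delta>0$, let $N_k(\delta)$ be the number of cylinders of depth $k$ in $T_\zeta$ that contain a point $\z$ with $\operatorname{diam}\hat\Phi^{-1}(\z)\ge\delta$.

\begin{prop}\label{count}
If $H$ is unstably connected and $|b|<1$, then for each $\delta>0$,
\[N_k(\delta)=o\big((d|b|^4)^k\big)\qquad\text{as }k\to\infty.\]
\end{prop}

\begin{proof}
Let $B\subset\Pi_0$ be a closed disk centered at $w_0$, of radius less than $\pi$. The motion is jointly continuous and each $h_w$ is injective. By compactness there is $\delta'>0$ such that $|h_w(x)-h_w(x')|\ge\delta'$ whenever $w\in B$, $x,x'\in D$ and $|x-x'|\ge\delta$. Below, $c$, $c'$ and $c''$ are positive constants independent of $k$ and $\xi$.

If $x\in\partial Q_k(\xi)$, then \eqref{harnack} and Lemma \ref{disks}(2) give
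\[u_x(w_0)\ge\frac{t_1-t_0}{d^kt_1-t_0}\,u_x(w_k)\ge\frac{t_1-t_0}{t_1}\,d^{-2k}.\]
By Harnack's inequality on $B$, it follows that
\begin{equation}\label{lower}
g_w\ge cd^{-2k}\quad\text{on }\partial\,h_w(Q_k(\xi)),\quad\text{for all }w\in B.
\end{equation}

Suppose that the cylinder $\{z_{-k}=\xi\}$ is one of those counted by $N_k(\delta)$. Then $Q_k(\xi)$ contains a fiber $Y$ of $\hat\Phi$ of diameter at least $\delta$, and $Y$ is connected by Theorem \ref{connected}. For $w\in B$, the set $h_w(Y)$ is connected, has diameter at least $\delta'$, and lies in $\{g_w=0\}$. Apply Lemma \ref{area} to $g_w$ on $h_w(Q_k(\xi))$, with $r=cd^{-2k}$ and $\mu=Md^{-k}$. The part of this domain where $g_w<cd^{-2k}$ then has area at least $c'd^{-k}$. The domains for different $\xi$ are disjoint, so
\[\area\{x\in D_w:g_w(x)<cd^{-2k}\}\ge c'd^{-k}N_k(\delta)\qquad(w\in B).\]

On the compact set $\{(x,w):w\in B,\ x\in D_w\}$, the map $\iota$ is injective and its Jacobian is bounded away from zero. Let $t_2=\max_B\re w$. Integrating over $w\in B$, we find that the set
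\[W_k=\{p\in\C^2:0<G^+(p)\le t_2,\ G^-(p)<cd^{-2k}\}\]
satisfies
\begin{equation}\label{vol}
\vol(W_k)\ge c''d^{-k}N_k(\delta).
\end{equation}

On the other hand, $W_k=H^{2k}(W_k')$, where
\[W_k'=\{p\in\C^2:0<G^+(p)\le t_2d^{-2k},\ G^-(p)<c\}.\]
The sets $W_k'$ are bounded and decreasing, with empty intersection, so their volumes tend to zero. The real Jacobian of $H^{2k}$ is $|b|^{4k}$. Hence $\vol(W_k)=o(|b|^{4k})$, and comparison with \eqref{vol} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(b)]
Here $d|b|^4\le1$. By Proposition \ref{count}, the integer $N_k(\delta)$ is zero for large $k$. So no fiber of $\hat\Phi$ has diameter $\delta$ or more. Since $\delta$ is arbitrary, every fiber of $\Phi$ over $T_\zeta$ is a point. This holds whenever $\log|\zeta|>t_0$, and any fiber of $\Phi$ is carried to such a fiber by an iterate of $H$. Thus $\Phi$ is injective, and hence a homeomorphism.
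\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
An external ray is a curve $\ell(t+i\theta)$, $t>0$, in a leaf. Its solenoidal angle is $(z_j/|z_j|)_{j\in\mathbb Z}$, where $\z$ is the image under $\Phi$ of any of its points. By \eqref{leaf}, $\Phi$ maps the ray onto the set of all points of $\Sigma_+$ with that angle. Since $\Phi$ is bijective, each angle belongs to exactly one ray. Also by \eqref{leaf}, the conjugacy $\Phi_2^{-1}\Phi_1$ is the identity in the leaf coordinate $w$, so it is holomorphic on leaves.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dim}]
The map $\sigma^n$ embeds $T_\zeta$ in $T_{\zeta^{d^n}}$ and multiplies both distances and masses by $d^{-n}$. So we may assume that $\log|\zeta|>t_0$. For every $k$, the set of $\z\in T_\zeta$ with $\operatorname{diam}\hat\Phi^{-1}(\z)\ge\delta$ is covered by $N_k(\delta)$ cylinders, each of diameter and mass $d^{-k}$. By Proposition \ref{count}, this set has measure zero and Hausdorff dimension at most $\log(d|b|^4)/\log d$. Now take the union over $\delta=1,\frac12,\frac13,\ldots$.
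\end{proof}

At the end of \cite{Mu}, the map $H(x,y)=(y,y^2-1.124-0.125x)$ studied by Oliva \cite{O} is given as a case in which the injectivity of $\Phi$ was unknown. If its Julia set is connected, as the computer pictures suggest, then $\Phi$ is a conjugacy by Theorem \ref{main}(b). Its hyperbolicity need not be verified.

Two cases are not settled here. The first is that of non-hyperbolic maps with $d^{-1/4}<|b|<1$, for which we have only Theorems \ref{connected} and \ref{dim}. The exponent $1/4$ comes from the worst-case use of Harnack's inequality in \eqref{lower}, and we have no reason to think that it is sharp. The second is that of volume-preserving maps with connected Julia set, if any exist, since Proposition \ref{escape} depends on dissipation.

\end{document}
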